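# Exact Agmon decay and the maximal sector of analyticity of linear and nonlinear bound states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study semilinear Schrödinger equations whose coefficients are analytic and asymptotically homogeneous at infinity. We prove that Agmon's upper bound gives the exact decay rate of every bound state in every direction. No positivity or symmetry is assumed, and the result covers all eigenfunctions of $-\Delta+V$ for every polynomial $V$ with positive definite leading part. We also determine the exact angle of holomorphic extension, which is $\pi/4$ for nonlinear harmonic oscillators. For power nonlinearities, singularities modelled on the one-dimensional soliton form at this angle. For the isotropic oscillator, the maximal cone of holomorphy at infinity is $\{|\operatorname{Im}z|<|\operatorname{Re}z|\}$.

## 1. Introduction

### 1.1 The problem and previous results

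Hermite functions are entire and, up to polynomial factors, have size $e^{-(|x|^2-|y|^2)/2}$ at $x+iy$. Cappiello and Nicola [7] asked how much of this survives nonlinear and variable-coefficient perturbations. In [6] they singled out two problems: to find the maximal domain of holomorphic extension, and the maximal domain of decay.

**Holomorphic extension.** Cappiello, Gramchev and Rodino [5] obtained extension to a strip. Cappiello and Nicola [7] obtained extension to $\{|y|<\varepsilon(1+|x|)\}$ with the bound $Ce^{-c|x|^2}$, for unspecified small $\varepsilon,c>0$. They also gave a one-dimensional example with singularities approaching the diagonals. For generic ordinary differential systems, Costin and Costin [10] described arrays of singularities along anti-Stokes directions. Costin and Tanveer [11] treated a particular evolution equation in one space variable.

**Real decay.** Agmon's theory [1] gives $|u|\le C_\varepsilon e^{-(1-\varepsilon)\rho}$, where $\rho$ is the Agmon distance. Carmona and Simon [8] proved matching lower bounds for positive ground states. For solutions that change sign, there are lower bounds on spherical averages [3, 13]. Herbst and Skibsted [15] determined directional rates for potentials that vanish at infinity; for $-\Delta+V$ the Agmon metric is then asymptotically Euclidean. In the semiclassical setting, Toth and Wu [17] proved reverse Agmon estimates near a caustic, under a control assumption and with a loss in the exponent.

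To my knowledge, the exact directional decay of excited states was not known even for general anisotropic quartic oscillators in the plane. Some regularity at infinity is necessary, since complex perturbations tending to zero can produce much faster decay [12].

We solve the two problems together. The extension up to the exact angle is what forces the lower bound on real space.

### 1.2 Setting

Let $d\ge2$, $\kappa>0$ and $\theta_*=\pi/(2\kappa)$. Write $g(\xi,\xi)=\sum g^{jl}\xi_j\xi_l$. For large $x\in\mathbb R^d$, consider
$$-g(x)(\partial,\partial)u+b(x)\cdot\nabla u+V(x)u=F(x,u,\nabla u).\tag{1}$$
Here $u$ takes values in $\mathbb C^N$, the coefficients on the left are $N\times N$ matrices, and $F$ is a polynomial in $(u,\nabla u)$ with no terms of degree $0$ or $1$.

Complex points are written $z=r\omega$, with $\omega\in\mathbb C^d$, $\omega\cdot\omega=1$, and $r$ on the Riemann surface of the logarithm. Scalars act on $r$, and $z\in\mathbb C^d$ serves as a local coordinate. A *cone* is a set invariant under positive dilations. A function is *holomorphic at infinity* in an open cone if it is holomorphic on an open set containing $RK$, for each compact subset $K$ of the cone and all $R\ge R(K)$. Put
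$$\Sigma=\{e^{i\theta}x:\ |\theta|<\theta_*,\ x\in\mathbb R^d\setminus0\}.$$

**Hypothesis (H).** All coefficients of (1) are holomorphic at infinity in an open cone $\mathcal U\supset\overline\Sigma$. Locally uniformly in $\mathcal U$, as $R\to\infty$,
$$g(Rz)\to g_0(z),\qquad R^{1-\kappa}b(Rz)\to0,\qquad R^{2-2\kappa}V(Rz)\to V_0(z),$$
and the coefficients of $F$ at $Rz$ are $O(R^M)$ for some $M$. The limits $g_0^{jl}$ and $V_0$ are scalar. At real points, $g_0$ is real, symmetric and positive definite, and $V_0>0$.

The *Agmon metric* on $\mathbb R^d\setminus0$ is the metric with dual norm
$$|p|_x=\big(g_0(x)(p,p)/V_0(x)\big)^{1/2}.$$
Let $\rho(x)$ be the distance from the origin in this metric. It is positive, continuous and homogeneous of degree $\kappa$. It need not be smooth.

A *bound state* is a polynomially bounded $C^2$ solution of (1) for large $|x|$, not identically zero near infinity, such that
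$$|F(x,u,\nabla u)|\le o(1)\big(|x|^{2\kappa-2}|u|+|x|^{\kappa-1}|\nabla u|\big)\qquad(|x|\to\infty).\tag{2}$$
Condition (2) holds if $F=0$, or if $u$ and $\nabla u$ decay rapidly. Nonlinearities containing $\bar u$ are included by passing to the system for $(u,\bar u)$. The setting covers the following examples.

- All $L^2$ eigenfunctions of $-\Delta+V$, where $V$ is a complex polynomial of degree $2\kappa-2>0$ whose leading part is positive on $\mathbb R^d\setminus0$.
- Schwartz solutions of nonlinear harmonic oscillators for the analytic scattering metrics of [7], with $\kappa=2$.
- All solutions of $-\Delta u+u=|u|^{2m}u$, $m\in\mathbb N$, that tend to zero, with $\kappa=1$.

### 1.3 Results

**Theorem A (exact decay).** *Assume (H), and let $u$ be a bound state. Then $u$ is holomorphic at infinity in an open cone containing $\Sigma$. For every $|\theta|<\theta_*$, as $R\to\infty$,*
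$$R^{-\kappa}\log|u(Re^{i\theta}x)|\longrightarrow-\cos(\kappa\theta)\,\rho(x)\quad\text{in }L^1_{\rm loc}(\mathbb R^d\setminus0).\tag{3}$$
*The left side is at most the right side plus $o(1)$, locally uniformly in $(\theta,x)$. In particular,*
$$\log|u(x)|=-(1+o(1))\rho(x)$$
*as $x\to\infty$ outside a set of density zero.*

An exceptional set is unavoidable, because nodal sets can reach infinity.

The next theorem shows that the angle $\theta_*$ is maximal for each solution and in each direction. For an integer $k\ge2$, let
$$Q(\sigma)=\Big(\frac{k+1}{2}\Big)^{\frac1{k-1}}\cosh\Big(\frac{(k-1)\sigma}{2}\Big)^{-\frac2{k-1}}$$
be the soliton solving $Q''=Q-Q^k$. Its singularities are the odd multiples of $i\pi/(k-1)$.

**Theorem B (singularities).** *Assume (H) and $N=1$. Let $u$ be a bound state, let $x_0\in\mathbb R^d\setminus0$, and let $B$ be a small ball centred at $z_*=e^{\pm i\theta_*}x_0$.*

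*(a) Suppose that $F=\gamma(x)u^k+{}$terms of lower degree in $(u,\nabla u)$, where $|\gamma(Rz)|\ge R^{-M}$ on compact subsets of $\mathcal U$ for large $R$. Fix $z_1=e^{i\theta_1}x_0\in B\cap\Sigma$. Then, for every large $R$, the germ of $u(R\,\cdot)$ at $z_1$ has no holomorphic extension to $B$.*

*(b) Suppose that $F=\gamma u^k$ with $\gamma\ne0$ constant. Every sequence $R_n\to\infty$ has a subsequence for which there are $z_n\to z_\infty\in B$, $\zeta\in\mathbb C^d$ and $a\in\mathbb C$ with*
$$g_0(z_\infty)(\zeta,\zeta)=V_0(z_\infty)=\gamma a^{k-1},$$
*such that an analytic continuation of $u$ satisfies*
$$R_n^{-\frac{2\kappa-2}{k-1}}\,u(R_nz_n+R_n^{1-\kappa}w)\longrightarrow aQ(\zeta\cdot w)\tag{4}$$
*locally uniformly on $\{\operatorname{Re}\zeta\cdot w>0\}$. If $\zeta\cdot w_*$ is a singularity of $Q$, then for each ball centred at $w_*$, only finitely many of the functions in (4) extend holomorphically to that ball.*

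**Theorem C (the isotropic oscillator).** *Assume (H) with $\kappa=2$, $g_0=I$, $V_0=z\cdot z$ and $\mathcal U\supset\{|\arg r|\le\pi/4\}$. Then every bound state is holomorphic at infinity in*
$$\Gamma=\{x+iy\in\mathbb C^d:\ |y|<|x|\},$$
*and*
$$R^{-2}\log|u(R(x+iy))|\longrightarrow-\tfrac12(|x|^2-|y|^2)\quad\text{in }L^1_{\rm loc}(\Gamma),$$
*with a locally uniform upper bound. Under the assumptions of Theorem B(a), $u$ is not holomorphic at infinity in any larger connected open cone.*

Theorem C applies to $-\Delta u+|x|^2u-\lambda u=F$ for every $\lambda\in\mathbb C$ and every $F$ with polynomial coefficients. So, outside a compact set, the Hermite bounds hold with every aperture $\varepsilon<1$ and every Gaussian constant below $1/2$. For $F=u^k$, the aperture cannot be improved and no bound state is entire.

**Scope.** The qualitative theorem of [7] also covers pseudodifferential operators of any order, which we do not treat. Its examples with poles along arbitrary rays show that the coefficients must be assumed holomorphic in the sector. Theorem B covers $|u|^{2m}u$ only when $u$ is real. In the anisotropic case we determine the exact angle over each real direction, but not the whole maximal cone.

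**Methods.** We use complex dilations [9], plurisubharmonic indicators [16], and the parameter trick for analyticity [2]. The one-sided formulation of the eikonal equation is that of Barron and Jensen [4]. The main new step is Proposition 7. In the variable $s=r^\kappa$ the sector is a half-plane, and a family of analytic discs then shows that the momenta governing the decay must be real.

## 2. Continuation up to the critical angle

Throughout, $h=R^{-\kappa}$ and $f_R(x)=f(Rx)$. For $|\theta|\le\theta_*$, let $(E_\theta)$ be the equation for $f(x)=u(e^{i\theta}x)$ obtained from (1).

The limits $g_0$ and $V_0$ are holomorphic and homogeneous of degrees $0$ and $2\kappa-2$. After rescaling, $(E_\theta)$ therefore reads
$$-h^2\tilde g(\partial,\partial)f_R+h\tilde b\cdot\nabla f_R+\tilde Vf_R=\tilde F(x,f_R,\nabla f_R),\tag{5}$$
where
$$\tilde g\to g_0,\qquad\tilde b\to0,\qquad\tilde V\to e^{2i\kappa\theta}V_0,$$
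and the coefficients of $\tilde F$ grow at most polynomially in $R$. This holds uniformly in $\theta$, on a fixed complex neighbourhood of any compact subset of $\mathbb R^d\setminus0$.

We use interior $W^{2,q}$ and Schauder estimates [14]. They remain valid for small matrix perturbations of a real scalar elliptic operator.

**Lemma 1 (Agmon's bound).** *Let $|\theta|<\theta_*$. Let $f$ be a polynomially bounded solution of $(E_\theta)$ for large real $x$, whose nonlinear term satisfies (2). Then, for every $\varepsilon>0$,*
$$|f|+|\nabla f|=O\big(e^{-(\cos\kappa\theta-\varepsilon)\rho}\big).$$

*Proof.* The function
$$A(x)=\liminf_{R\to\infty,\ x'\to x}\big(-h\log|f_R(x')|\big)$$
is lower semicontinuous, nonnegative and homogeneous of degree $\kappa$.

Choose a smooth function $\varphi$, homogeneous of degree $\kappa$, with $|\nabla\varphi|_x\le1$ and $\varphi\ge(1-\varepsilon)\rho$. To construct it, average $\rho(Sx)$ against a smooth probability density on matrices $S$ near the identity, and multiply by a constant slightly less than $1$. Let $m=\min A/\varphi$. By compactness of the sphere, the bound on $f$ follows once we show $m\ge\cos\kappa\theta$.

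Suppose $m$ is finite and attained at $x_0$. Choose $R_n\to\infty$ realizing $A(x_0)$, and let $x_n$ maximize
$$h_n\log|f_{R_n}(x)|+m\varphi(x)-|x-x_0|^2$$
on a small closed ball about $x_0$. Then $x_n\to x_0$. Set
$$W_n(y)=f_{R_n}(x_n+h_ny)/|f_{R_n}(x_n)|,\qquad p=m\nabla\varphi(x_0).$$
We have $|W_n(0)|=1$ and $|W_n(y)|\le e^{-p\cdot y+o(1)}$ locally uniformly. By (2), (5) and interior estimates, a subsequence converges in $C^1_{\rm loc}$ to a nonzero solution of
$$g_0(x_0)(\partial,\partial)W=e^{2i\kappa\theta}V_0(x_0)W.$$

Since $e^{p\cdot y}W$ is bounded, the Fourier transform gives a real $\xi$ with
$$g_0(x_0)(p+i\xi,p+i\xi)=e^{2i\kappa\theta}V_0(x_0).$$
Taking real parts and moduli gives $|p|_{x_0}^2-|\xi|_{x_0}^2=\cos2\kappa\theta$ and $|p|_{x_0}^2+|\xi|_{x_0}^2\ge1$. Hence $m\ge|p|_{x_0}\ge\cos\kappa\theta$.

The gradient bound follows from interior estimates for $y\mapsto f_R(x+hy)$. ∎

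**Lemma 2 (uniform analyticity).** *For every $c>0$ there is $\delta=\delta(c)>0$ with the following property. Suppose that $|\theta|\le\theta_*$, that $f$ solves $(E_\theta)$ for large real $x$, and that $|f|+|\nabla f|=O(e^{-c|x|^\kappa})$. Then, for large $|r|$, $f$ extends holomorphically to $\{|\arg r|<\delta,\ |\operatorname{Im}\omega|<\delta\}$ and is $O(e^{-\delta|r|^\kappa})$ there.*

*Proof.* Fix $|x_0|=1$, and put $a=2^{-\kappa}c/5$ and $\mu=e^{i\kappa\theta}$. For large $R$ we have $|f_R|+|\nabla f_R|\le e^{-4a/h}$ on $|x-x_0|\le\frac12$. Add a variable by setting
$$w(x,t)=e^{(2a+i\mu t)/h}f_R(x).$$
Equation (5) becomes $L_Rw=G_R(x,t,w,\nabla w)$, where
$$L_R=-\tilde g(\partial_x,\partial_x)-i\mu^{-1}\tilde b\cdot\nabla_x\partial_t-\mu^{-2}\tilde V\partial_t^2\ \longrightarrow\ L=-g_0(\partial_x,\partial_x)-V_0\partial_t^2.$$
The operator $L$ is real and elliptic.

A monomial of degree $j\ge2$ in $\tilde F$ acquires the factor $h^{-2}e^{-(j-1)(2a+i\mu t)/h}$. So the coefficients of the polynomial $G_R$ tend to zero, uniformly for complex $|t|\le a$. Also, $w\to0$ in $C^1$ for real $|t|\le a$.

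Take a ball $D\subset\mathbb R^{d+1}$ about $(x_0,0)$ such that the coefficients converge on the complex ball of twice the radius, and $w\to0$ in $C^1$ on its real part. The radius depends only on $a$ and $\mathcal U$. Interior estimates give $w\to0$ in $C^{2,1/2}(\overline D)$.

Let $\chi\in C_c^\infty(D)$ equal $1$ at the centre. For small real $\xi$, the map $\Phi_\xi(y)=y+\chi(y)\xi$ is a diffeomorphism of $D$, and $w\circ\Phi_\xi$ solves
$$L_{R,\xi}v=G_{R,\xi}(v)\ \text{ in }D,\qquad v=w\ \text{ on }\partial D.$$
The coefficients are given by the chain rule. They extend holomorphically to small complex $\xi$, with values in $C^{0,1/2}(\overline D)$, and $\|L_{R,\xi}-L\|_{C^{2,1/2}\to C^{0,1/2}}\le C|\xi|+o(1)$.

Rewrite the equation as $Lv=(L-L_{R,\xi})v+G_{R,\xi}(v)$, and invert the Dirichlet problem for $L$ [14, Theorem 6.14]. For $|\xi|<\delta_0$ and large $R$, this defines a contraction of the unit ball of $C^{2,1/2}(\overline D)$. Here $\delta_0$ is independent of $f$, $x_0$, $\theta$ and $R$.

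The fixed point $v_\xi$ is holomorphic in $\xi$. By uniqueness it equals $w\circ\Phi_\xi$ for real $\xi$. Thus $\xi\mapsto v_\xi(x_0,0)$ extends $w$ holomorphically, with bound $1$.

Setting $t=0$, we find that $f_R$ extends to $|z-x_0|<\delta_0$ with bound $e^{-2a/h}$. The resulting extensions of $f$ agree on overlaps, because they are defined on balls with real centres. ∎

Say that $\theta\in[0,\theta_*]$ is *reached* if, for some $\varepsilon>0$, $u$ extends holomorphically to
$$\{|r|>1/\varepsilon,\ |\arg r|<\theta+\varepsilon,\ |\operatorname{Im}\omega|<\varepsilon\}\tag{6}$$
and is $O(e^{-\varepsilon|r|^\kappa})$ there.

**Proposition 3.** *For a bound state, every $\theta<\theta_*$ is reached. Moreover, it is impossible that $|u|+|\nabla u|=O(e^{-|r|^\kappa})$ on $e^{i\theta}\mathbb R^d$ for every $|\theta|<\theta_*$.*

*Proof.* Lemmas 1 and 2 show that $0$ is reached. Suppose $\theta<\theta_*$ is reached. Then $u(e^{\pm i\theta}x)$ solves $(E_{\pm\theta})$, and it satisfies (2) by Cauchy's estimates. By Lemma 1 we may apply Lemma 2 with
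$$c=\tfrac12\cos(\kappa\theta)\min_{|x|=1}\rho.$$
The new extensions agree with the old one near $e^{\pm i\theta}\mathbb R^d$. So $\min(\theta+\delta(c)/2,\theta_*)$ is reached. The step is uniform on compact subsets of $[0,\theta_*)$, which proves the first assertion.

If the bound in the second assertion held, we could take $c=1$ at every step, and $\theta_*$ would be reached. For real $\omega$, the function $s\mapsto u(s^{1/\kappa}\omega)$ would then be holomorphic and $O(e^{-\varepsilon|s|})$ on a half-plane $\operatorname{Re}s\ge C$. But a nonzero bounded holomorphic function $f$ on this half-plane satisfies $\int\log|f(C+it)|(1+t^2)^{-1}dt>-\infty$. So $u$ would vanish near infinity. ∎

The sets (6) have connected pairwise intersections that contain the large real points. Hence $u$ is holomorphic at infinity in an open cone $\mathcal V$ with $\Sigma\subset\mathcal V\subset\mathcal U$. On each compact $K\subset\mathcal V$ we have $|u_R|\le e^{-c_K/h}$ for large $R$.

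## 3. Indicators

We abbreviate plurisubharmonic to psh, and allow the constant $-\infty$.

**Lemma 4.** *(a) Let $w$ be psh on the ball $|z|<2\delta$, with $w\le M$ for some $M\ge0$, and $w\le0$ at real points. Then $w(z)\le2M|\operatorname{Im}z|/\delta$ for $|z|<\delta$.*

*(b) Let $w\le0$ be psh on $\{\max|z_j|<2\}$. Then $\int_{[-1,1]^d}|w|\le C_d|w(z)|$ whenever $\max|z_j|\le1$.*

*Proof.* (a) For $z=x+iy$, restrict $w$ to the points $x+\tau y/|y|$ with $|\tau|<\delta$ and $\operatorname{Im}\tau>0$. The harmonic measure of the semicircle at $\tau=i|y|$ is $\frac4\pi\arctan(|y|/\delta)$.

(b) In one variable, $-w$ is a Green potential plus a nonnegative harmonic function. Harnack's inequality handles the harmonic part. The Green function satisfies
$$\int_{-1}^1G(x,\tau)\,dx\le C(2-|\tau|)\le C'G(z,\tau)\qquad(|z|\le1),$$
which handles the potential. Now apply this result in each variable in turn. ∎

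Put $v_R=h\log|u_R|$. These functions are psh and negative on any given relatively compact open subset of $\mathcal V$, once $R$ is large. They satisfy
$$v_R(\lambda z)=\lambda^\kappa v_{\lambda R}(z)\qquad(\lambda>0).\tag{7}$$

Let $T=(T_j)$ be a decreasing sequence of nonempty subsets of $(0,\infty)$ with $\inf T_j\to\infty$. Its *indicator* is
$$\psi_T(z)=\lim_{j\to\infty}\ \sup\{v_R(z'):R\in T_j,\ |z'-z|<1/j\}.$$
This is the decreasing limit of the upper regularizations of $\sup_{R\in T_j}v_R$. It is therefore psh and negative on $\mathcal V$. It has two further properties.

**(I1)** If $\varphi$ is continuous and $\psi_T\le\varphi$ on a compact set, then $v_R\le\varphi+o(1)$ on that set for $R\in T_j$, as $j\to\infty$. This follows by compactness.

**(I2)** At a real point $z$, the value $\psi_T(z)$ is unchanged if $z'$ is restricted to real points. Indeed, suppose $v_R\le m\le0$ on a small real ball for all $R\in T_j$. Lemma 4(a) gives $v_R(z')\le m+C|\operatorname{Im}z'|$ near its centre, with $C$ independent of $R$.

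Call $T$ *long* if for every $\lambda>0$ and every $j$ there is $l$ with $\lambda T_l\subset T_j$. By (7), $\psi_T$ is then homogeneous of degree $\kappa$. The sequence $T_j=[j,\infty)$ is long. Its indicator $\psi_*$ dominates all the others.

**Lemma 5 (complex eikonal equation).** *Let $\varphi$ be real and $C^1$. Suppose $\psi_T-\varphi$ has a finite local maximum at $z_0\in\mathcal V$. Then $\zeta=2\partial_z\varphi(z_0)$ satisfies*
$$g_0(z_0)(\zeta,\zeta)=V_0(z_0).$$

*Proof.* This is a rescaling argument in the style of Wiman and Valiron. Choose $R_n\in T_n$ realizing $\psi_T(z_0)$. Let $z_n$ maximize $v_{R_n}-\varphi-|z-z_0|^2$ on a small closed ball. By (I1), $z_n\to z_0$. The holomorphic functions
$$W_n(w)=u_{R_n}(z_n+h_nw)/|u_{R_n}(z_n)|$$
satisfy $|W_n(0)|=1$ and $|W_n(w)|\le e^{\operatorname{Re}\zeta\cdot w+o(1)}$, locally uniformly on $\mathbb C^d$. By the theorems of Montel and Liouville, a subsequence converges to $e^{\zeta\cdot w}W_0$ with $|W_0|=1$.

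Divide (5), with $\theta=0$, by $|u_{R_n}(z_n)|$ and pass to the limit. The nonlinear term tends to zero, because it is at least quadratic and $|u_{R_n}(z_n)|$ is exponentially small. ∎

**Lemma 6.** *If $T$ is long, then $\psi_T(e^{i\theta}x)\le\cos(\kappa\theta)\psi_T(x)$ for real $x$ and $|\theta|<\theta_*$.*

*Proof.* Let $\psi_T(x)\le-q<0$. The function $s\mapsto\psi_T(s^{1/\kappa}x)$ is subharmonic and negative on $\operatorname{Re}s>0$, and is at most $-qs$ for $s>0$. On a sector $0<\arg s<\alpha<\pi/2$, the Phragmén–Lindelöf principle bounds it by the linear function
$$-q|s|\sin(\alpha-\arg s)/\sin\alpha.$$
Let $\alpha\to\pi/2$. Negative arguments are treated in the same way. ∎

## 4. Proof of Theorem A

### 4.1 Homogeneous indicators

**Proposition 7.** *If $T$ is long, then on $\mathbb R^d\setminus0$ either $\psi_T\equiv-\infty$ or $\psi_T=-\rho$.*

*Proof.* Let $A=-\psi_T$ on $\mathbb R^d\setminus0$. This function is lower semicontinuous and homogeneous. By Lemma 1 and (I2), $A\ge\rho$. We claim that, for smooth $\varphi$,
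$$A-\varphi\text{ has a finite local minimum at }x_0\quad\Longrightarrow\quad|\nabla\varphi(x_0)|_{x_0}=1.\tag{8}$$

*Step 1: normalization.* By homogeneity, assume $|x_0|=1$ and $\varphi(x_0)=A(x_0)$. Take real-analytic coordinates $\eta$ on the sphere centred at $x_0$, complexify them, and put $s=r^\kappa$. Thus $x_0=(1,0)$.

Choose a real quadratic polynomial $q(\eta)$ that lies below $\varphi(1,\eta)$ near $0$ and has the same value and gradient at $0$. Then $sq(\eta)\le A(s,\eta)$ for $s>0$ and small real $\eta$. Since $A(s,0)=sq(0)$, the functions $sq$ and $\varphi$ have the same gradient at $x_0$.

For small $\delta>0$, the function
$$\Psi(s,\eta)=\psi_T(s,\eta)+\operatorname{Re}\big(sq(\eta)\big)$$
is psh near $\{|\arg s|\le\pi/4,\ |\eta|\le4\delta\}$. It satisfies $\Psi(1,0)=0$ and $\Psi\le C|s|$. By Lemma 6, $\Psi\le0$ whenever $\eta$ is real, even for complex $s$. Lemma 4(a) now gives
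$$\Psi(s,\eta)\le C|s|\,|\operatorname{Im}\eta|\qquad(|\arg s|\le\pi/4,\ |\eta|<2\delta).\tag{9}$$

*Step 2: analytic discs improve (9).* Let $\alpha,\beta\in\mathbb R^{d-1}$, with $|\alpha|<\delta$ and $\beta\ne0$ small. Put $\varepsilon=(|\beta|/\delta)^{1/2}$. On
$$S=\{|s|>\varepsilon,\ |\arg s|<\pi/4\},$$
consider the subharmonic function
$$f(s)=\Psi(s,\alpha+i\beta s^{-2}).$$
On $\overline S$ we have $|\alpha+i\beta s^{-2}|<2\delta$ and $\operatorname{Re}s^{-2}\ge0$. By (9),
$$f(s)\le C|s||\beta|\operatorname{Re}s^{-2}.$$
Hence $f-C\varepsilon|\beta|\operatorname{Re}s^{-2}$ is nonpositive on the arc $|s|=\varepsilon$. It is also nonpositive on the two boundary rays, where $\operatorname{Re}s^{-2}=0$. Its upper limit at infinity is nonpositive. The maximum principle gives
$$f(s)\le C\varepsilon|\beta|\operatorname{Re}s^{-2}\quad\text{on }S.$$

Every point $(s,\eta)$ near $(1,0)$ with $\operatorname{Im}\eta\ne0$ lies on one of these discs: take $\beta=\operatorname{Im}\eta/\operatorname{Re}s^{-2}$ and $\alpha=\operatorname{Re}\eta+\beta\operatorname{Im}s^{-2}$. Therefore
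$$\Psi(s,\eta)\le C'|\operatorname{Im}\eta|^{3/2}\quad\text{near }(1,0).$$

So the $C^1$ function $-\operatorname{Re}(sq)+C'|\operatorname{Im}\eta|^{3/2}$ touches $\psi_T$ from above at $x_0$, in a full complex neighbourhood. Lemma 5 applies with the real covector $\zeta=-\nabla\varphi(x_0)$. This proves (8).

*Step 3: $A$ is $1$-Lipschitz.* Distances in this step refer to the Agmon metric. Suppose $A(x)<\infty$. Let $y$ be so close to $x$ that $\ell=\operatorname{dist}(x,y)<\ell_0$, where $\ell_0$ is less than the injectivity radius at $y$.

Given $\varepsilon>0$, choose a smooth function $\chi$ on $[0,\ell_0)$ with $\chi'\ge1+\varepsilon$, with $\chi(t)=(1+\varepsilon)t$ for $t\le\ell$, and with $\chi\to\infty$ at $\ell_0$. The function $A+\chi(\operatorname{dist}(\cdot,y))$ attains a finite minimum. By (8), it can do so only at $y$. Hence
$$A(y)\le A(x)+(1+\varepsilon)\ell.$$

Since $\mathbb R^d\setminus0$ is connected, $A$ is either identically infinite or finite and locally $1$-Lipschitz. In the second case it tends to $0$ at the origin by homogeneity. Integrating along paths from the origin gives $A\le\rho$. ∎

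If $\psi_*\equiv-\infty$ on real points, then $\psi_*\equiv-\infty$ on $\Sigma$ by Lemma 6. Upper semicontinuity, (I1) and Cauchy's estimates would then contradict the second assertion of Proposition 3. We conclude that
$$\psi_*(x)=-\rho(x),\qquad\psi_*(e^{i\theta}x)\le-\cos(\kappa\theta)\rho(x).\tag{10}$$

### 4.2 Convergence at all scales

Formula (10) identifies an upper limit. We now exclude faster decay along subsequences.

**Proposition 8.** *For every $T$, we have $\psi_T(e^{i\theta}x)=-\cos(\kappa\theta)\rho(x)$ on $\Sigma$.*

*Proof.* Let $K=\{s^{1/\kappa}\omega:s_1\le s\le s_2,\ \omega\in E\}$, where $0<s_1<s_2$ and $E$ is a closed cap with nonempty interior in the real sphere. Put
$$D(R)=\max_K(v_R+\rho).$$
For large $R$, this function is finite and continuous. By (10), (I1) and (I2), $\limsup D=0$. We show that $D(R)\to0$.

Otherwise there are $\varepsilon>0$ and $a_n<b_n$ with $a_n\to\infty$ such that
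$$D(a_n)\to0,\qquad D\ge-\varepsilon\ \text{ on }[a_n,b_n],\qquad D(b_n)=-\varepsilon.$$
For $\omega\in E$, consider the subharmonic functions
$$f_{n,\omega}(s)=v_{b_n}(s^{1/\kappa}\omega)+\rho(\omega)\operatorname{Re}s.$$
They are at most $-\varepsilon$ on $[s_1,s_2]$. By (10), they are at most $o(1)$ on compact subsets of the right half-plane, uniformly in $\omega$.

Let $H$ be the harmonic measure of $[s_1,s_2]$ in that half-plane. Apply the maximum principle on the relatively compact sets $\{H>\tau\}$ and let $\tau\downarrow0$. This gives $f_{n,\omega}\le-\varepsilon H+o(1)$ locally uniformly. Hopf's lemma gives $H(s)\ge cs$ for $0<s\le s_2$. By (7),
$$D(tb_n)=\max_{\omega\in E,\ s_1\le s\le s_2}t^{-\kappa}f_{n,\omega}(t^\kappa s)\le-\varepsilon cs_1+o(1),$$
locally uniformly for $t\in(0,1]$.

Put $c'=\varepsilon cs_1/2$. A diagonal argument gives $L_n\to\infty$ with $D\le-c'$ on $[b_n/L_n,b_n]$. Since $D(a_n)\to0$, we have $a_n<b_n/L_n$ for large $n$. Thus
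$$-\varepsilon\le D\le-c'\quad\text{on }[b_n/L_n,b_n].$$

The sequence $T'_j=\bigcup_{n\ge j}[jb_n/L_n,\ b_n/j]$, with empty intervals omitted, is long. Its indicator is finite somewhere on $K$, because $D\ge-\varepsilon$. By (I2), it is at most $-\rho-c'$ in the interior of $K$. This contradicts Proposition 7.

Hence $D(R)\to0$ for every such $K$. Shrinking $K$ to a point shows that every indicator equals $-\rho$ on real points. Finally, for real $\omega$, the function $\psi_T(s^{1/\kappa}\omega)+\rho(\omega)\operatorname{Re}s$ is subharmonic and nonpositive on the half-plane. It vanishes on the positive axis, so it vanishes identically. ∎

*End of the proof of Theorem A.* The extension was proved in Section 2. The upper bound follows from (10) and (I1).

Fix $\theta$, a number $\varepsilon>0$, and a compact set of real points $x_0$. Write $m=-\cos(\kappa\theta)\rho(x_0)$. By upper semicontinuity and (I1), for all small $\ell$ and all large $R$ the function
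$$w_R(z)=v_R\big(e^{i\theta}(x_0+\ell z)\big)-m-\varepsilon$$
is nonpositive on $\{\max|z_j|<2\}$. The same $\ell$ works for all $x_0$ in the compact set.

By Proposition 8, every sequence $R_n\to\infty$ has a subsequence and points $z_n\to0$ with $w_{R_n}(z_n)\to-\varepsilon$. Lemma 4(b) therefore gives
$$\limsup_{R\to\infty}\int_{[-1,1]^d}|w_R|\le C_d\,\varepsilon.$$
Tiling with cubes of side $2\ell$ proves (3). The last assertion of the theorem follows from convergence in measure on dyadic annuli. ∎

## 5. Proof of Theorem B

We take $z_*=e^{i\theta_*}x_0$. The other sign is treated in the same way.

### 5.1 Part (a)

Suppose $u_R$ extends to $B$ along a sequence $R\to\infty$. The extension solves (5) with $\theta=0$. Let $B'$ be a smaller concentric ball of radius less than $1$, and let $z$ maximize
$$|u_R|\operatorname{dist}(\cdot,\partial B')^k$$
on $B'$. Put $m=|u_R(z)|$ and $\ell=\operatorname{dist}(z,\partial B')$.

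On the ball of radius $\ell/2$ about $z$ we have $|u_R|\le2^km$. So $|\nabla^ju_R(z)|\le Cm\ell^{-j}$ for $j=1,2$. If $m\ge1$, the equation at $z$ gives
$$m^k\le R^{M'}m^{k-1}\ell^{-k}$$
for a fixed $M'>0$. In all cases, $m\ell^k\le R^{M'}$.

Hence the indicator $\psi$ of the extensions along this sequence is psh and nonpositive on $B'$. By Proposition 8,
$$\psi(e^{i\theta}x_0)=-\cos(\kappa\theta)\rho(x_0)$$
for $\theta<\theta_*$ close to $\theta_*$. Upper semicontinuity gives $\psi(z_*)=0$. The maximum principle then gives $\psi\equiv0$, which contradicts the displayed formula. ∎

### 5.2 Part (b)

Put $U_n=R_n^{-(2\kappa-2)/(k-1)}u_{R_n}$. If $z_n\to z_\infty\in B$, the functions $W_n(w)=U_n(z_n+h_nw)$ solve equations whose coefficients converge, locally uniformly on $\mathbb C^d$, to those of
$$-g_0(z_\infty)(\partial,\partial)W+V_0(z_\infty)W=\gamma W^k.\tag{11}$$

*Step 1: convergence propagates.* Suppose that $g_0(z_\infty)(\nu,\nu)\ne0$ and that $W_n\to Y(\nu\cdot w)$ locally uniformly near a hyperplane $\nu\cdot w=\sigma_0$. On each bounded part of the hyperplane, the Cauchy data of $W_n$ are eventually bounded in terms of $|Y(\sigma_0)|+|Y'(\sigma_0)|$.

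The Cauchy–Kovalevskaya theorem, with the uniform bounds from its proof by majorants, extends $W_n$ to bounded parts of the set $|\nu\cdot w-\sigma_0|<\tau$. The extensions are uniformly bounded. The radius $\tau$ depends only on the bound for the data, on $\nu$ and on (11). By Vitali's theorem, the convergence persists there. Repeating this step, the convergence persists along every path along which $Y$ continues analytically.

*Step 2: there is a nonzero limit.* As in the proof of Holmgren's theorem, we sweep by the convex lenses
$$\Omega_t=\{e^{i\theta}(x+iy):\ |y|<t(\varepsilon^2-|x-x_0|^2)\},\qquad0<t\le1.$$
At a boundary point with $y\ne0$, the complex conormal $\nu$ is proportional to $-2t(x-x_0)+iy/|y|$. Normalize $|\nu|=1$. Fix $\varepsilon$ so small that $|g_0(\nu,\nu)|$ and $|V_0|$ are bounded below at all such points.

Next fix $\theta<\theta_*$ so close to $\theta_*$ that $\Omega_{1/2}$ contains the closed arc from $e^{i\theta}x_0$ to $z_*$. We may also arrange that $\overline{\Omega_1}\subset B$. Choose $m>0$ with $|\gamma|m^{k-1}\le\frac12\min_{\overline{\Omega_1}}|V_0|$.

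Let $t_n$ be the largest $t\le1$ such that $U_n$ continues to $\Omega_t$ with $|U_n|\le m$. For small $t_0$ we have $\overline{\Omega_{t_0}}\subset\mathcal V$. This and part (a) give $t_0\le t_n\le\frac12$ for large $n$.

Consider any points $z_n\in\partial\Omega_{t_n}$, and pass to a subsequence with $z_n\to z_\infty$. If $z_\infty$ has $y=0$, then $z_\infty\in\mathcal V$ and $U_n\to0$ near it.

Otherwise, along a further subsequence, the rescaled lenses converge to a half-space $\{\operatorname{Re}\nu\cdot w>0\}$. There $W_n$ converges to a holomorphic function bounded by $m$. By Liouville's theorem on the hyperplanes $\nu\cdot w=\text{const}$, the limit has the form $Y(\nu\cdot w)$. If $Y=0$, Step 1 shows that $W_n$ extends to a ball $|w|<\tau_1$ and tends to zero there. The radius $\tau_1$ is independent of the sequence.

Suppose all these limits $Y$ vanish. Then, for large $n$, $U_n$ extends with bound $m$ to every ball of radius $\tau_1h_n$ centred on $\partial\Omega_{t_n}$. If two of these balls meet, their intersection meets the convex set $\Omega_{t_n}$, so the extensions agree. This extends $U_n$ to a larger lens and contradicts the definition of $t_n$. Hence some limit $Y$ is nonzero.

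*Step 3: the limit is the soliton.* Evaluate $g_0$ and $V_0$ at $z_\infty$. Choose $a$ and $\lambda$ with
$$\gamma a^{k-1}=V_0=\lambda^2g_0(\nu,\nu),\qquad\operatorname{Re}\lambda\ge0.$$
Then $q(\sigma)=Y(\sigma/\lambda)/a$ solves $q''=q-q^k$ on the half-plane $\Pi=\{\operatorname{Re}(\sigma/\lambda)>0\}$, and $|q|^{k-1}\le\frac12$.

The half-plane $\Pi$ contains horizontal rays going to the right. Along such a ray, $(|q|^2)''\ge|q|^2$. Since $q$ is bounded, it tends to zero, and hence so do $q''$ and $q'$. Conservation of energy gives $q'^2=q^2-\frac2{k+1}q^{k+1}$. Integrating,
$$q^{1-k}=\frac2{k+1}\cosh^2\frac{(k-1)(\sigma-\sigma_0)}2$$
for some $\sigma_0\in\mathbb C$.

The zeros of the right side form a doubly infinite vertical progression, and none of them lies in $\Pi$. So $\lambda>0$, and $\Pi$ lies to the right of $\sigma_0$. Absorbing a root of unity into $a$, we get $q(\sigma)=Q(\sigma-\sigma_0)$.

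Put $\zeta=\lambda\nu$, and translate $z_n$ by $O(h_n)$ to make $\sigma_0=0$. Step 1 and the monodromy theorem give (4) on the whole half-space.

Finally, suppose that infinitely many $W_n$ extend to a ball about $w_*$. By Step 1, they are uniformly bounded on a small circle about $w_*$ in a complex line transverse to $\zeta\cdot w=\text{const}$. They are then uniformly bounded inside the circle. This is impossible, because $Q$ is unbounded near $\zeta\cdot w_*$. ∎

## 6. Proof of Theorem C

In polar coordinates, $\Gamma=\{\operatorname{Re}z\cdot z>0\}=\{|\arg r|<\pi/4\}$. For $O\in SO(d,\mathbb C)$, the substitution $z\mapsto Oz$ preserves (H), $g_0$ and $V_0$. It does so uniformly for $O$ in compact sets.

Take a path $e^{i\theta_t}O_t$, $0\le t\le1$, starting at the identity, with $|\theta_t|<\pi/4$. Suppose $u$ has been continued along it up to time $t$, with Gaussian decay on a conic neighbourhood of $e^{i\theta_t}O_t(\mathbb R^d\setminus0)$. Lemmas 1 and 2 apply to $u(e^{i\theta_t}O_tx)$, with $c$ and $\delta$ independent of $t$. As in Proposition 3, finitely many steps continue $u$ along the whole path.

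The group $SO(d,\mathbb C)$ fibres over the complex sphere. So every path in $\Gamma$ starting at a real point $x$ has the form $\lambda_te^{i\theta_t}O_tx$ with $\lambda_t>0$. Thus $u$, regarded as a germ at infinity along a ray, continues along every path of rays in $\Gamma$.

Such germs satisfy the identity theorem, so the monodromy theorem applies to them. The maps $x+iy\mapsto x+ity$ retract $\Gamma$ onto $\mathbb R^d\setminus0$, where $u$ is single-valued. Hence $u$ is single-valued and holomorphic at infinity in $\Gamma$.

Each $u(Ox)$ is a bound state, and $\rho(x)=|x|^2/2$. Proposition 8, applied to these bound states, shows that every indicator of $u$ equals $-\frac12\operatorname{Re}z\cdot z$ on $\Gamma$. So the psh functions $v_R+\frac12\operatorname{Re}z\cdot z$ are at most $o(1)$ on compact sets, and their suprema over each ball tend to zero. The sub-mean-value inequality gives convergence to zero in $L^1_{\rm loc}(\Gamma)$.

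Finally, the points $e^{\pm i\pi/4}Ox$ are exactly the points of $\partial\Gamma$ with $z\cdot z\ne0$, and they are dense in $\partial\Gamma$. Any larger connected open cone contains one of them. Theorem B(a), applied to $u(Ox)$, excludes an extension there. ∎
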